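# Dispersive estimates for Schrödinger operators with sharp regularity and decay in all dimensions $n\ge4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ on $\mathbb R^n$, $n\ge4$, for large potentials in a scaling-critical space with exactly $(n-3)/2$ derivatives. In particular, the high-frequency estimate holds for all $C^k$ potentials whose local $C^k$ norms decay like $\langle x\rangle^{-\delta}$ if and only if $k\ge (n-3)/2$ and $\delta>(n+1)/2$. For symbol-type potentials, $\delta>2$ suffices. This proves two conjectures of Cardoso, Cuevas and Vodev, and shows that the Goldberg–Visan counterexample is sharp in every dimension.

## 1. Introduction

Let $n\ge4$ and $H=-\Delta+V$, with $V$ real. Throughout,
$$\nu=\frac{n-3}{2},\qquad p=\frac{2n}{n+1}.$$
We study the estimates
$$\|e^{-itH}\chi_a(H)\|_{1\to\infty}\le C|t|^{-n/2},\tag{1.1}$$
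$$\|e^{-itH}P_{ac}\|_{1\to\infty}\le C|t|^{-n/2}.\tag{1.2}$$
Here $a>0$, and $\chi_a$ is real and smooth, vanishes on $(-\infty,a]$, and equals $1$ near $+\infty$.

Let $B$ be the unit ball. Define
$$\mathcal C^k_\delta=\{V:\|V(x+\cdot)\|_{C^k(B)}\lesssim\langle x\rangle^{-\delta}\},\qquad
\mathcal S^k_\delta=\{V:\|V(x+\tfrac12\langle x\rangle\,\cdot)\|_{C^k(B)}\lesssim\langle x\rangle^{-\delta}\},$$
where $C^k$ is the Hölder class if $k\notin\mathbb Z$. In $\mathcal S^k_\delta$ each derivative gains one power of decay.

### Previous results

For $n=3$ no regularity is needed. Estimate (1.2) holds in the scaling-critical global Kato class, by Rodnianski–Schlag [RS] for small potentials and by Beceanu–Goldberg [BG] for large ones under spectral assumptions.

For $n\ge4$, Goldberg and Visan [GV] showed that for each $k<\nu$ the estimate fails for some compactly supported $V\in C^k$. To my knowledge, the best positive results are the following.

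- Journé–Soffer–Sogge [JSS] treat decaying potentials with $\hat V\in L^1$. Moulin–Vodev [MV] lowered the required decay to $\delta>n-1$. On the Hölder scale this needs $k>n/2$.
- Cardoso–Cuevas–Vodev [CCV3] prove (1.1) in $\mathcal C^k_\delta$ for $\delta>n-1$ and $k>k_n$, with some $k_n<n/2$.
- The wave operator bounds of Yajima and Finco–Yajima [Y, FY] cover $k>\frac{n-2}{2}-\frac1{n-1}$ and $\delta>n+2$.
- For $n=4,5$, [CCV1] covers $k>\nu$, with $\delta>3$ and $\delta>5$ respectively. At $k=\nu$, [CCV2] has a logarithmic loss of derivatives.
- For $n=5,7$, Erdoğan–Green [EG] reach $k=\nu$, assuming $|V|\lesssim\langle x\rangle^{-(3n+5)/2-\epsilon}$ and some decay of the derivatives. They also outline an approach to higher odd dimensions.

Cardoso, Cuevas and Vodev conjectured that (1.1) holds in every dimension for $V\in\mathcal C^k_\delta$ with $k>\nu$ and $\delta>n-1$ [CCV1, CCV3]. They also suggested that it holds in a symbol class contained in $\mathcal S^k_\delta$, with $k>\nu$ and $\delta>2$ [CCV1, (1.5)].

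### New results

Fix a real radial Schwartz function $\phi$ with $\hat\phi=1$ on $|\xi|\le1$ and $\hat\phi=0$ on $|\xi|\ge2$. For $N\in2^{\mathbb Z}$ put $\phi_N=N^n\phi(N\cdot)$ and $P_NV=(\phi_N-\phi_{N/2})*V$. Define
$$V^\sharp(x)=\sup_N N^{\nu}|P_NV(x)|,\qquad \mathcal X=\{V\in L^{n/2}:\ \|V\|_{\mathcal X}:=\|V^\sharp\|_{L^{p,1}}<\infty\},$$
where $L^{p,1}$ is the Lorentz space. Since $n/p=\nu+2$, this norm is invariant under $V\mapsto\lambda^2V(\lambda\cdot)$ for dyadic $\lambda$.

For $V\in L^{n/2}$ we define $H$ as a form sum. We call zero *regular* if $(-\Delta+V)u=0$ has no nonzero solution in $L^{2n/(n-2)}$. This is the usual condition that zero is neither an eigenvalue nor a resonance.

**Theorem 1.** *Let $n\ge4$ and let $V\in\mathcal X$ be real. Then (1.1) holds for every $a>0$. If zero is regular, then (1.2) holds.*

**Corollary 2.** *These conclusions hold for real $V$ in each of the following cases:*

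1. $V\in\mathcal C^{\nu}_\delta$ *with* $\delta>(n+1)/2$;
2. $V\in\mathcal S^{\nu}_\delta$ *with* $\delta>2$;
3. $V=(-\Delta)^{-\nu/2}g$ *with* $g\in L^{p,1}$.

Cases 1 and 2 prove the two conjectures, and include the endpoint $k=\nu$. Case 1 is optimal in both exponents.

**Theorem 3.** *Let $k\ge0$ and $\delta>0$. Every real $V\in\mathcal C^k_\delta$ satisfies (1.1) for some $a>0$ if and only if*
$$k\ge\frac{n-3}2\quad\text{and}\quad\delta>\frac{n+1}{2}.$$
*Moreover, Theorem 1 is false if $L^{p,1}$ is replaced by $L^{p,q}$ for any $q>1$.*

The necessity of $k\ge\nu$ is the result of [GV]. The necessity of $\delta>(n+1)/2$ comes from a new smooth example.

We also obtain the sharp wave estimate. At this regularity, wave estimates were known for $4\le n\le7$ [CV].

**Corollary 4.** *Let $V\in\mathcal X$ be real and $\psi\in C_c^\infty(0,\infty)$. Then*
$$\|e^{it\sqrt H}\psi(H/\Lambda^2)\|_{1\to\infty}\le C\Lambda^n\langle\Lambda t\rangle^{-(n-1)/2}$$
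*for all $\Lambda\ge1$, and for all $\Lambda>0$ if zero is regular.*

We do not address $L^p$ bounds for wave operators. Nor do we claim that $\mathcal X$ contains the Fourier–Lebesgue classes of [JSS, Y].

### Method

The main step is an exponential bound for all terms of the Born series. We divide each term by the free kernel and decompose every potential in frequency. The quotient is then exactly band-limited in its spatial variables.

We split the term at one potential and use this band limitation to smooth the kernel at that point. The time integral is estimated by van der Corput's lemma in a Wiener algebra in the variable $1/t$. Such norms reproduce themselves, so the argument can be iterated without differentiating any potential. A suitable choice of the splitting point keeps the constants exponential.

Several ingredients have precedents. The Fourier expansion of Born terms is in the spirit of [JSS]. For the first Born term, the gain from the time integral appears in [CCV1, Lemma 4.2]. The use of Wiener's lemma for large potentials follows [BG], and the treatment of a long Born remainder follows [Y, GV].

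### Quoted resolvent estimates

Write $R_0(\zeta)=(-\Delta-\zeta)^{-1}$, $R(\zeta)=(H-\zeta)^{-1}$, $2_*=\frac{2n}{n+2}$ and $2^*=\frac{2n}{n-2}$.

**(R1)** ([KRS, Gu]; see [Mi, Proposition 1.1].) For $\zeta\notin[0,\infty)$,
$$\|R_0(\zeta)\|_{2_*\to2^*}\lesssim1,\qquad \|R_0(\zeta)\|_{2_*\to\frac{2(n+1)}{n-1}}\lesssim|\zeta|^{-1/(2n+2)}.$$

**(R2)** ([Mi, Lemma 1.3 and Theorem 1.4].) If $V\in L^{n/2}$ is real and $E>0$, then $\|R(E+i\epsilon)\|_{2_*\to2^*}$ stays bounded as $\epsilon\downarrow0$.

Section 6 also uses standard short-range scattering theory, which is stated there.

## 2. The space $\mathcal X$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator, which is bounded on $L^{p,1}$. Since $P_NV=\phi_{2N}*P_NV$,
$$\sum_N|P_NV|\le\sum_NN^{-\nu}|\phi_{2N}|*V^\sharp\lesssim|x|^{\nu-n}*V^\sharp .$$
As $1/p-\nu/n=2/n$, the Hardy–Littlewood–Sobolev inequality gives
$$\Big\|\sum_N|P_NV|\Big\|_{n/2}\lesssim\|V\|_{\mathcal X}.\tag{2.1}$$

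**Proof of Corollary 2, given Theorem 1.** For every $x$ and $r>0$ we claim that
$$V^\sharp(x)\lesssim r^{-\nu}\big(\|V(x+r\,\cdot)\|_{C^\nu(B)}+\mathcal MV(x)\big).\tag{2.2}$$
If $Nr\le1$, use $|P_NV|\lesssim\mathcal MV$. If $Nr>1$, split $V$ with a smooth cutoff to $x+rB$. By Taylor's formula and the vanishing moments of the kernel of $P_N$, the inner part contributes $O((Nr)^{-\nu})\|V(x+r\cdot)\|_{C^\nu(B)}$ to $P_NV(x)$. By rapid decay of that kernel, the outer part contributes $O((Nr)^{-\nu})\mathcal MV(x)$. This proves (2.2).

In cases 1 and 2 we may assume $\delta<n$, so that $\mathcal MV\lesssim\langle x\rangle^{-\delta}$. Taking $r=1$ in case 1 gives $V^\sharp\lesssim\langle x\rangle^{-\delta}$. Taking $r=\langle x\rangle/2$ in case 2 gives $V^\sharp\lesssim\langle x\rangle^{-\delta-\nu}$. Both decay rates exceed $(n+1)/2=n/p$, so $V\in\mathcal X$. In case 3, $V\in L^{n/2}$ and $V^\sharp\lesssim\mathcal Mg$. ∎

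Smooth functions are not dense in $\mathcal X$. The following substitute is enough.

**Lemma 2.1.** *Let $V\in\mathcal X$ be real and $\epsilon>0$. Then $V=V_*+W$ with $V_*,W\in\mathcal X$ real, $\|V_*\|_{\mathcal X}<\epsilon$, and $|W(x)|\le C_K\langle x\rangle^{-K}$ for every $K$.*

*Proof.* For large $A$ let $E_A=\{|x|\le A,\ V^\sharp(x)\le A\}$, and put
$$W=\sum_{N\ge1/A}\phi_{2N}*(1_{E_A}P_NV).$$
Since $|1_{E_A}P_NV|\le AN^{-\nu}1_{|x|\le A}$ and $\nu>0$, the function $W$ is bounded and rapidly decreasing.

We have $V_*=V-W=\sum_N\phi_{2N}*g_N$, where $g_N=P_NV$ for $N<1/A$ and $g_N=1_{E_A^c}P_NV$ otherwise. Bernstein's inequality gives $\|P_NV\|_\infty\lesssim N^2\|V\|_{n/2}$. Hence $|g_N|\le N^{-\nu}U_A$, where
$$U_A=1_{E_A^c}V^\sharp+\min(V^\sharp,C_VA^{-\nu-2}).$$
It follows that
$$|P_LV_*|\lesssim\sum_{N\ge L/8}N^{-\nu}\mathcal MU_A\lesssim L^{-\nu}\mathcal MU_A .$$
Finally, $\|U_A\|_{L^{p,1}}\to0$ as $A\to\infty$, by dominated convergence. ∎

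For $U\ge0$ define a Kato-type norm, with the supremum taken over all lines $\ell$ and all points $y\in\ell$:
$$\|U\|_{\mathcal K}=\sup_{\ell,\ y\in\ell}\int\frac{U(z)\,dz}{|z-y|\operatorname{dist}(z,\ell)^\nu}.$$
The weight is homogeneous about $y$ of degree $-\nu-1=-n/p'$. Its restriction to the unit sphere lies in $L^{p'}$, because $\nu p'=\frac{n(n-3)}{n-1}<n-1$. So the weight lies in $L^{p',\infty}$, and
$$\|U\|_{\mathcal K}\lesssim\|U\|_{L^{p,1}}.\tag{2.3}$$

## 3. A bilinear estimate

In Sections 3 and 4, implicit constants depend only on $n$ and $\phi$. For $t\ne0$ with $\operatorname{Im}t\le0$, the kernel of $e^{it\Delta}$ is
$$k_t(x)=(4\pi it)^{-n/2}e^{i|x|^2/4t}.$$
For dyadic $S$ we write $k^S_t=e^{it\Delta}\phi_S$.

### Local Wiener norms

For $T\in\pm2^{\mathbb Z}$ let $J_T$ be the closed interval with endpoints $T/2$ and $2T$. For $f$ continuous on $J_T$ put
$$\|f\|_T=\inf\Big\{\|\mu\|:\ f(t)=\int_{\mathbb R}e^{is/4t}\,d\mu(s)\ \text{ on }J_T\Big\},$$
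where $\|\mu\|$ is the total variation. This norm is submultiplicative, and $\|e^{is/4t}\|_T=1$ for real $s$. Rescaling the embedding $H^1(\mathbb R)\subset\mathcal FL^1$ gives
$$\sup_{J_T}|f|\le\|f\|_T\lesssim\sup_{J_T}\big(|f|+|tf'|\big).\tag{3.1}$$

By the Hahn–Banach and Riesz theorems, $\|f\|_T$ is the supremum of $|\int f\varphi\,dt|$ over test functions $\varphi$ in the interior of $J_T$ with $\sup_s|\int e^{is/4t}\varphi\,dt|\le1$. In particular, Minkowski's integral inequality holds for $\|\cdot\|_T$.

Call $f$ *admissible* if it is entire, has polynomial growth in $\operatorname{Im}t\le0$, and satisfies $\sup_T\|f\|_T<\infty$. The next lemma represents such functions using only $s\ge0$. Put $\Omega(t)=it/(1+it)^2$.

**Lemma 3.1.** *Let $f$ be admissible and $\tau>0$. There is a measure $\mu$ on $[0,\infty)$ such that, for all real $t\neq0$,*
$$\Omega(t/\tau)f(t)=\int_0^\infty e^{is/4t}d\mu(s),\qquad\|\mu\|\lesssim\sum_{T\in\pm2^{\mathbb Z}}\min\Big(\frac{|T|}\tau,\frac\tau{|T|}\Big)\|f\|_T .$$

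*Proof.* Take a smooth partition of unity $\sum_T\psi(t/T)=1$ on $\mathbb R\setminus\{0\}$, with $\operatorname{supp}\psi\subset[1/2,2]$. As a function of $\sigma=1/4t$, the bump $\psi(t/T)\Omega(t/\tau)$ is the Fourier transform of a function with $L^1$ norm $O(\min(|T|/\tau,\tau/|T|))$. Multiplying by $f$ and summing gives
$$\Omega(t/\tau)f(t)=\int_{\mathbb R} e^{is\sigma}h(s)\,ds,$$
where $\|h\|_1$ obeys the stated bound.

In particular, the left side is bounded for real $t$. By Phragmén–Lindelöf it is bounded for $\operatorname{Im}t<0$. It is therefore a bounded holomorphic function of $\sigma$ in the upper half-plane. By the Paley–Wiener theorem, $h=0$ on $(-\infty,0)$. ∎

**Lemma 3.2.** *Let $\Phi$ be real, $C^2$ and convex on a compact interval $I$. Then*
$$\Big\|\int_Ie^{i\Phi(\theta)/4t}d\theta\Big\|_T\lesssim\min\Big(|I|,\ \frac{|T|}{\inf_I|\Phi'|},\ \Big(\frac{|T|}{\inf_I\Phi''}\Big)^{1/2}\Big).$$

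*Proof.* The first bound is Minkowski's inequality. For the second, write
$$e^{i\Phi/4t}=\frac{4t}{i\Phi'}\,\partial_\theta e^{i\Phi/4t}$$
and integrate by parts, using $\|t\|_T\lesssim|T|$ and the monotonicity of $1/\Phi'$.

For the third, the set where $|\Phi'|\le\beta$ has length at most $2\beta/\inf\Phi''$. Its complement consists of at most two intervals, which contribute $O(|T|/\beta)$. Now optimize in $\beta$. ∎

### The estimate

Fix $x,y\in\mathbb R^n$, a line $\ell$ containing both, and $z\notin\ell$. Put $\gamma(\theta)=y+\theta(x-y)$ and $d=\operatorname{dist}(z,\ell)$. Define
$$B_S(f,g)(t)=t\int_0^1k^S_{t\theta(1-\theta)}\big(z-\gamma(\theta)\big)\,f\big((1-\theta)t\big)\,g(\theta t)\,d\theta .$$

**Proposition 3.3.** *Let $(f_\alpha)$ and $(g_\beta)$ be finite families of admissible functions with $\sum_\alpha\|f_\alpha\|_T\le1$ and $\sum_\beta\|g_\beta\|_T\le1$ for all $T$. Then, for all $T$,*
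$$\sum_{\alpha,\beta}\sum_{S\in2^{\mathbb Z}}S^{-\nu}\|B_S(f_\alpha,g_\beta)\|_T\lesssim\frac1{d^{\nu}}\Big(\frac1{|z-x|}+\frac1{|z-y|}\Big).$$

*Proof.* We take $T>0$. For $T<0$ the same proof applies, with $|T|$ in place of $T$ in the scales and bounds.

By the symmetry $(\theta,x,y,f,g)\leftrightarrow(1-\theta,y,x,g,f)$, it suffices to bound the contribution of $\theta\le1/2$ by $Cr^{-1}d^{-\nu}$, where $r=|z-y|\ge d$. We use two elementary bounds, valid for all $L>0$:
$$\int_{\mathbb R}\Big\langle\frac{z-\gamma(\theta)}L\Big\rangle^{-n-1}|x-y|\,d\theta\lesssim L\langle d/L\rangle^{-n},\qquad\sum_{\lambda\in L2^{\mathbb Z}}\lambda^\nu\langle\lambda d\rangle^{-n}\lesssim d^{-\nu}.\tag{3.2}$$
The second holds because $0<\nu<n$.

**Step 1: reduction to exponentials.** Split $(0,1/2]$ into the intervals $I_\Theta=[\Theta/2,\Theta]$, where $\Theta=\frac12,\frac14,\dots$. Write $\tau=T\Theta$ and $u=t\theta(1-\theta)$. For $t\in J_T$ and $\theta\in I_\Theta$ we have
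$$\frac{(1-\theta)t}T,\ \frac{\theta t}\tau\in[\tfrac14,2],\qquad u\in[\tau/8,2\tau].$$
Apply Lemma 3.1 to $f_\alpha$ at scale $T$ and to $g_\beta$ at scale $\tau$. This gives measures $\mu_\alpha$ and $\mu'_{\beta,\Theta}$ on $[0,\infty)$ with
$$\sum_\alpha\|\mu_\alpha\|\lesssim1,\qquad\sup_\Theta\sum_\beta\|\mu'_{\beta,\Theta}\|\lesssim1.$$
The contribution of $I_\Theta$ to $B_S(f_\alpha,g_\beta)$ is $\iint b_{S,\Theta,s,s'}\,d\mu_\alpha(s)\,d\mu'_{\beta,\Theta}(s')$, where
$$b_{S,\Theta,s,s'}(t)=\int_{I_\Theta}\exp\Big(\frac i{4t}\Big(\frac s{1-\theta}+\frac{s'}\theta\Big)\Big)\frac{t\,k^S_u(z-\gamma(\theta))}{\Omega((1-\theta)t/T)\,\Omega(\theta t/\tau)}\,d\theta.$$
The reciprocal of the denominator is bounded, together with all its derivatives with respect to $t\partial_t$ and $\Theta\partial_\theta$.

Since $\mu_\alpha$ does not depend on $\Theta$ or $S$, it suffices to prove that for each $s\ge0$,
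$$\sum_{S,\Theta}S^{-\nu}\sup_{s'\ge0}\|b_{S,\Theta,s,s'}\|_T\lesssim r^{-1}d^{-\nu}.\tag{3.3}$$

**Step 2: the terms with $\tau S^2\le1$.** Here $k_u^S(X)=S^n(e^{iuS^2\Delta}\phi)(SX)$ with $uS^2\le2$. The exponential in $b$ has norm one, and (3.1) applies to the other factors. Thus
$$\|b_{S,\Theta,s,s'}\|_T\lesssim TS^n\int_{I_\Theta}\langle S(z-\gamma(\theta))\rangle^{-n-1}d\theta.$$
Put $\theta_0=(TS^2)^{-1}$. The sum of the right side over $\Theta\le\theta_0$ is at most
$$S^{n-2}\cdot\frac1{\theta_0}\int_0^{\theta_0}\langle S(z-\gamma(\theta))\rangle^{-n-1}d\theta .$$
If $\theta_0|x-y|\le r/2$, the average is $O(\langle Sr\rangle^{-n-1})$. Otherwise we apply the first bound in (3.2) with $L=1/S$. In both cases the average is $O((Sr)^{-1}\langle Sd\rangle^{-n})$.

Since $n-3=2\nu$, the contribution of these terms to (3.3) is
$$\lesssim r^{-1}\sum_SS^{\nu}\langle Sd\rangle^{-n}\lesssim r^{-1}d^{-\nu}.$$

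**Step 3: the terms with $\tau S^2>1$.** Expanding the square in $k_u*\phi_S$ gives
$$k_u^S(X)=k_u(X)\,h\Big(\frac X{uS},\frac1{uS^2}\Big),\qquad h(Y,\epsilon)=\int e^{-iY\cdot v/2+i\epsilon|v|^2/4}\phi(v)\,dv.$$
The function $h$ and its $\epsilon$-derivatives are Schwartz in $Y$, uniformly for $|\epsilon|\le8$. We also have the identity
$$\frac{|z-\gamma(\theta)|^2}{\theta(1-\theta)}=\frac{|x-z|^2}{1-\theta}+\frac{|z-y|^2}\theta-|x-y|^2.\tag{3.4}$$
Hence $b_{S,\Theta,s,s'}=\int_{I_\Theta}e^{i\Phi(\theta)/4t}A(t,\theta)\,d\theta$, where
$$\Phi(\theta)=\frac{\rho_1^2}{1-\theta}+\frac{\rho_2^2}{\theta}-|x-y|^2,\qquad\rho_1=\sqrt{|x-z|^2+s},\qquad\rho_2=\sqrt{r^2+s'}\ge r,$$
$$A(t,\theta)=\frac{t\,(4\pi iu)^{-n/2}\,h\big(\frac{z-\gamma(\theta)}{uS},\frac1{uS^2}\big)}{\Omega((1-\theta)t/T)\,\Omega(\theta t/\tau)}.$$

We first bound the amplitude. With $m(\theta)=T\tau^{-n/2}\langle(z-\gamma(\theta))/(\tau S)\rangle^{-n-1}$, estimate (3.1) gives
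$$\|A(\cdot,\theta)\|_T\lesssim m(\theta),\qquad\|\partial_\theta A(\cdot,\theta)\|_T\lesssim\Big(\frac1\Theta+\frac{|x-y|}{\tau S}\Big)m(\theta).$$
By the first bound in (3.2),
$$\sup_{I_\Theta}\|A\|_T+\int_{I_\Theta}\|\partial_\theta A\|_T\,d\theta\lesssim T\tau^{-n/2}\Big\langle\frac d{\tau S}\Big\rangle^{-n}.\tag{3.5}$$

Next we claim that, for every subinterval $I\subset I_\Theta$,
$$\Big\|\int_Ie^{i\Phi/4t}d\theta\Big\|_T\lesssim\frac{\Theta\sqrt\tau}{r}\,e_\Theta,\qquad
e_\Theta=\begin{cases}r/(\Theta\rho_1),&\Theta\rho_1\ge r/4,\\ \min(r/\sqrt\tau,\ \sqrt\tau/r),&\Theta\rho_1<r/4.\end{cases}\tag{3.6}$$
To see this, put $\rho=\max(\Theta\rho_1,\rho_2)$ and note that
$$\Phi'=\frac{\rho_1^2}{(1-\theta)^2}-\frac{\rho_2^2}{\theta^2},\qquad\Phi''\ge\frac{2\rho_2^2}{\theta^3}.$$

- If $\Theta\rho_1/\rho_2\notin[1/4,4]$, then $|\Phi'|\gtrsim\rho^2/\Theta^2$ on $I_\Theta$. Lemma 3.2 bounds the integral by $C\Theta\min(1,\tau/\rho^2)$.
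- Otherwise $\Phi''\gtrsim\rho^2/\Theta^3$. Lemma 3.2 bounds the integral by $C\Theta\sqrt\tau/\rho$.

The bound $C\Theta\sqrt\tau/\rho$ thus holds in both cases, which proves the first line of (3.6). If $\Theta\rho_1<r/4$, then $\rho_2\ge r$ forces the first case, with $\rho\ge r$. This proves the second line.

The numbers $e_\Theta$ do not depend on $S$ or $s'$. Summing geometric series gives $\sum_\Theta e_\Theta\lesssim1$.

Now integrate by parts in $\theta$, using (3.5), (3.6) and $T\Theta=\tau$:
$$\|b_{S,\Theta,s,s'}\|_T\lesssim\frac{e_\Theta}r\,\tau^{-\nu}\Big\langle\frac d{\tau S}\Big\rangle^{-n}.$$
By the second bound in (3.2), the contribution of these terms to (3.3) is
$$\lesssim\frac1r\sum_\Theta e_\Theta\sum_S(\tau S)^{-\nu}\Big\langle\frac d{\tau S}\Big\rangle^{-n}\lesssim r^{-1}d^{-\nu}.\qquad∎$$

## 4. The Born series

Let $(V_N)$ be a finite family of complex-valued functions, indexed by dyadic numbers, such that
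$$\hat V_N\in L^1,\qquad\operatorname{supp}\hat V_N\subset\{|\xi|\le2N\},\qquad|V_N|\le N^{-\nu}U.\tag{4.1}$$
For a word $\mathbf N=(N_1,\dots,N_m)$ and $\operatorname{Im}t\le0$, consider the Born term
$$(-it)^m\int_{0<\theta_1<\dots<\theta_m<1}e^{i(1-\theta_m)t\Delta}V_{N_m}e^{i(\theta_m-\theta_{m-1})t\Delta}\cdots V_{N_1}e^{i\theta_1t\Delta}\,d\theta.\tag{4.2}$$
Its kernel is $k_t(x-y)\,a_{\mathbf N}(t,x,y)$, where $a_\emptyset=1$ and
$$a_{\mathbf N}=(-it)^m\int_{0<\theta_1<\dots<\theta_m<1}\int e^{i\sum_j\xi_j\cdot\gamma(\theta_j)}e^{-itQ}\prod_j\frac{\hat V_{N_j}(\xi_j)\,d\xi_j}{(2\pi)^n}\,d\theta,\tag{4.3}$$
$$Q=\sum_{j,l}\big(\min(\theta_j,\theta_l)-\theta_j\theta_l\big)\,\xi_j\cdot\xi_l\ \ge0 .$$
Indeed, for $t=-is$ with $s>0$, the product of the heat kernels in (4.2), divided by $k_t(x-y)$, is the joint density of a Brownian bridge from $y$ to $x$. Its characteristic function is the exponential in (4.3). The formula extends to $\operatorname{Im}t<0$ by analyticity. It extends to real $t\neq0$ by continuity, after pairing with functions in $L^1\cap L^2$.

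Formula (4.3) has two consequences.

- The function $a_{\mathbf N}$ is entire in $t$, and is $O_{\mathbf N}(|t|^m)$ for $\operatorname{Im}t\le0$.
- In each of the variables $x$ and $y$, it is the Fourier transform of a finite measure supported in $|\xi|\le2\sum_jN_j$.

**Theorem 4.1.** *There is a constant $C_1$, depending only on $n$, such that under (4.1), for all $m\ge0$,*
$$c_m:=\sup_{x,y,T}\ \sum_{\mathbf N\text{ of length }m}\|a_{\mathbf N}(\cdot,x,y)\|_T\le(C_1\|U\|_{\mathcal K})^m .$$

*Proof.* We have $c_0=1$. Let $m\ge1$ and assume that $c_0,\dots,c_{m-1}$ are finite. Then the amplitudes of all shorter words are admissible.

**Splitting a word.** Fix $j$, write $\mathbf N=(\mathbf N',N_j,\mathbf N'')$, and set $\theta=\theta_j$ in (4.2). By (3.4),
$$k_{(1-\theta)t}(x-z)\,k_{\theta t}(z-y)=k_t(x-y)\,k_{t\theta(1-\theta)}(z-\gamma(\theta)).$$
So for $\operatorname{Im}t<0$,
$$a_{\mathbf N}(t,x,y)=-it\int_0^1\!\!\int k_{t\theta(1-\theta)}(z-\gamma(\theta))\,F(z)\,dz\,d\theta,$$
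where
$$F(z)=a_{\mathbf N''}((1-\theta)t,x,z)\,V_{N_j}(z)\,a_{\mathbf N'}(\theta t,z,y).$$
If $S\ge2\sum_iN_i$, then $F=\phi_S*F$, so we may replace $k$ by $k^S$. We may then let $t$ become real, which gives
$$a_{\mathbf N}(\cdot,x,y)=-i\int V_{N_j}(z)\,B_S\big(a_{\mathbf N''}(\cdot,x,z),\,a_{\mathbf N'}(\cdot,z,y)\big)\,dz.\tag{4.4}$$

**Choosing the splitting point.** Let $l_j=\min(j,m+1-j)$. Since $\sum_jl_j^{-2}<4$, every word has an index $j$ with
$$\sum_iN_i\le4l_j^2N_j.$$
Assign one such $j$ to each word. Let $L_j$ be the power of $2$ in $[8l_j^2,16l_j^2)$. Then (4.4) applies with $S=L_jN_j$, and $|V_{N_j}|\le L_j^\nu S^{-\nu}U$.

Take norms in (4.4) and sum over the words assigned to $j$. Enlarge the resulting sum to all $\mathbf N'$ of length $j-1$, all $\mathbf N''$ of length $m-j$, and all dyadic $S$. Apply Proposition 3.3 for each $z$ and integrate against $U(z)$. This gives
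$$c_m\le C_0\|U\|_{\mathcal K}\sum_{j=1}^ml_j^{2\nu}\,c_{j-1}c_{m-j}.\tag{4.5}$$

**Solving the recursion.** Put $K=2^{2\nu+4}C_0\|U\|_{\mathcal K}$. We show by induction that $c_m\le K^m(m+1)^{-2\nu-2}$. Since $j(m+1-j)\ge l_j(m+1)/2$, inequality (4.5) gives
$$c_m\le C_0\|U\|_{\mathcal K}K^{m-1}\Big(\frac2{m+1}\Big)^{2\nu+2}\sum_jl_j^{-2}\le K^m(m+1)^{-2\nu-2}.\qquad∎$$

By (3.1) and Phragmén–Lindelöf, the sum of the $a_{\mathbf N}$ over words of length $m$ is bounded by $c_m$ throughout $\operatorname{Im}t\le0$. The potential $\sum_NV_N$ is bounded, so its Born series converges in $L^2$ operator norm. If $C_1\|U\|_{\mathcal K}\le1/2$, we conclude that
$$\big|e^{-it(-\Delta+\sum_NV_N)}(x,y)\big|\le2|k_t(x-y)|,\qquad\operatorname{Im}t\le0,\ t\ne0.\tag{4.6}$$

## 5. Proof of Theorem 1

Write $V=V_*+W$ as in Lemma 2.1, with $\|V_*\|_{\mathcal X}$ smaller than a dimensional constant. By (2.1) and Sobolev's inequality, $H_*=-\Delta+V_*\ge0$. From now on constants may depend on $V$.

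### 5.1 Expansion in $W$

For $\operatorname{Im}t\le0$ and $\eta\in\mathbb C$, write
$$e^{-it(H_*+\eta W)}=\sum_{m\ge0}\eta^mD_m(t).$$
Thus $D_m$ is given by (4.2), with $H_*$ in place of $-\Delta$ and $W$ in place of every $V_{N_j}$. As an operator on $L^2$, $D_m(t)$ is holomorphic in $\operatorname{Im}t<0$, strongly continuous up to the boundary, and of norm $O(|t|^m)$. For real $t$, the operator $D_m(-t)$ is both the adjoint and the complex conjugate of $D_m(t)$.

**Lemma 5.1.** *For every $m$, we have $|D_m(t)(x,y)|\le C_m|k_t(x-y)|$ when $\operatorname{Im}t\le0$ and $t\ne0$.*

*Proof.* First replace $V_*$ and $W$ by their truncations $\sum_{1/L\le N\le L}P_N(\cdot)$. The functions $V_N=P_N(V_*+\eta W)$ satisfy (4.1) with $U=V_*^\sharp+|\eta|W^\sharp$. Here $\hat V_N\in L^1$ by the Hausdorff–Young inequality, since $V_N\in L^p$ and $\hat V_N$ has compact support.

By (2.3), estimate (4.6) holds for $|\eta|\le\eta_0$, with $\eta_0>0$ independent of $L$. Cauchy's estimates give the lemma for the truncated potentials, with $C_m=2\eta_0^{-m}$.

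As $L\to\infty$, the truncations converge in $L^{n/2}$. By Sobolev's inequality, the truncated operators $H_*$ are nonnegative and converge in the norm resolvent sense. The truncations of $W$ are uniformly bounded, so they converge strongly as operators on $L^2$. Hence the truncated $D_m(t)$ converge strongly, and the kernel bound passes to the limit. ∎

Put $w=\langle x\rangle^{-n}$ and write $W=wvw$, where $v$ is bounded and rapidly decreasing. For $\operatorname{Im}\zeta>0$ let $G(\zeta)=(H_*-\zeta)^{-1}$, and define
$$G_m(\zeta)=(-GW)^mG=i\int_0^\infty e^{it\zeta}D_m(t)\,dt,\qquad\Gamma(\zeta)=wG(\zeta)w .$$
Unitarity and Lemma 5.1 give
$$\|wD_0(t)w\|_{2\to2}\lesssim\langle t\rangle^{-n/2},\qquad t\in\mathbb R.\tag{5.1}$$
For $t\ne0$ these operators are Hilbert–Schmidt. They are weakly continuous in $t$, hence Bochner measurable by Pettis's theorem. So $\Gamma$ extends to a norm-continuous family of compact operators on $\operatorname{Im}\zeta\ge0$.

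**Lemma 5.2.** *For $M$ sufficiently large and all real $t$,*
$$\|wD_M(t)\|_{1\to2}+\|D_M(t)w\|_{2\to\infty}\lesssim\langle t\rangle^{-n/2}.$$

*Proof.* By duality and conjugation it suffices to treat $wD_M(t)$ for $t>0$. For $t\ge1$, use Lemma 5.1 and $w\in L^2$. For $0<t\le1$, Fourier inversion reduces the claim to
$$\|wG_M(\zeta)\|_{1\to2}\lesssim|\zeta|^{-2},\qquad\operatorname{Im}\zeta=1.\tag{5.2}$$

By (R1) and the smallness of $\|V_*\|_{n/2}$, the operator $G=(1+R_0V_*)^{-1}R_0$ is uniformly bounded from $L^{2_*}$ to $L^{2^*}$. Since $\Gamma=wR_0(1-V_*G)w$, the second bound in (R1) gives
$$\|\Gamma(\zeta)\|_{2\to2}\lesssim|\zeta|^{-1/(2n+2)}.$$

Lemma 5.1 at imaginary times shows that the kernel of $G(-1)$ is dominated by a multiple of that of $(1-\Delta)^{-1}$. So $G(-1)$ maps $L^{q_1}$ to $L^{q_2}$ whenever $0\le1/q_1-1/q_2\le1/(2n)$. The resolvent identity gives
$$G(\zeta)=\sum_{j=1}^n(\zeta+1)^{j-1}G(-1)^j+(\zeta+1)^nG(\zeta)G(-1)^n.$$
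For such exponents in $[1,2]$ and $\operatorname{Im}\zeta=1$, it follows that $G(\zeta)$ maps $L^{q_1}$ to $L^{q_2}+L^2$ with norm $O(|\zeta|^n)$. Both $W$ and $w^{-1}W$ map $L^{q_2}+L^2$ to $L^{q_2}$. After $n$ steps we obtain
$$\|w^{-1}(WG(\zeta))^n\|_{1\to2}\lesssim|\zeta|^{n^2}.$$
Finally,
$$wG_M=(-1)^M(\Gamma v)^{M-n}\,\Gamma\,w^{-1}(WG)^n,$$
so (5.2) holds for large $M$. ∎

### 5.2 Inversion

Let $\mathcal E$ consist of the negative eigenvalues of $H$, together with $0$ if zero is not regular. Since $V$ is form-compact, the negative spectrum is discrete and can accumulate only at $0$.

**Lemma 5.3.** *The set $\mathcal E$ is compact, and $1+\Gamma(E)v$ is invertible for every real $E\notin\mathcal E$.*

*Proof.* For $\operatorname{Im}\zeta>0$, the resolvent identity gives
$$(1+\Gamma v)^{-1}=1-wRw\,v,\qquad wRw=(1+\Gamma v)^{-1}\Gamma.\tag{5.3}$$
Let $E\notin\mathcal E$ with $E\neq0$. Then $wR(E+i\epsilon)w$ stays bounded as $\epsilon\downarrow0$. This is clear for $E<0$, and follows from (R2) for $E>0$. A norm limit of operators with uniformly bounded inverses is invertible, so $1+\Gamma(E)v$ is invertible.

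Now suppose zero is regular. As $\epsilon\downarrow0$, the operator $G(-\epsilon):L^{2_*}\to L^{2^*}$ converges strongly to
$$G(0):=\big(1+(-\Delta)^{-1}V_*\big)^{-1}(-\Delta)^{-1}.$$
Thus $\Gamma(0)=wG(0)w$. If $h+\Gamma(0)vh=0$, then $u=-G(0)wvh\in L^{2^*}$ satisfies $wu=h$ and $(-\Delta+V)u=0$. So $h=0$. By the Fredholm alternative, $1+\Gamma(E)v$ is invertible at $E=0$, and hence for $E$ near $0$.

An eigenfunction $u$ with eigenvalue $E<0$ gives the nonzero element $wu$ of $\ker(1+\Gamma(E)v)$. So when zero is regular, the eigenvalues do not accumulate at $0$. Therefore $\mathcal E$ is compact in all cases. ∎

Let $\mathcal W$ be the set of transforms $\int e^{itE}F(t)\,dt$, where $F$ is Bochner measurable with values in $\mathcal B(L^2)$ and $\|F(t)\|\lesssim\langle t\rangle^{-n/2}$. It is an algebra because $n/2>1$. We need the following form of Wiener's lemma.

**Lemma 5.4.** *Let $A\in\mathcal W$ and $\chi\in C_c^\infty(\mathbb R)$. If $1+A(E)$ is invertible on $\operatorname{supp}(1-\chi)$, then $(1-\chi)(1+A)^{-1}\in1+\mathcal W$.*

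*Proof.* Since $\langle t_1+\dots+t_j\rangle\le j\max_i\langle t_i\rangle$, every kernel $F$ as above satisfies
$$\sup_t\langle t\rangle^{n/2}\|F^{*j}(t)\|\le j^{1+n/2}\,\|F\|_{L^1}^{j-1}\,\sup_t\langle t\rangle^{n/2}\|F(t)\|.$$
So a Neumann series converges in $1+\mathcal W$ whenever the kernel has $L^1$ norm less than one.

Take $\varphi\in C_c^\infty$ equal to $1$ near $0$. The functions
$$(1-\varphi(\epsilon E))A(E),\qquad\varphi\big((E-E_0)/\epsilon\big)\big(A(E)-A(E_0)\big)$$
belong to $\mathcal W$. The $L^1$ norms of their kernels tend to $0$ with $\epsilon$, by continuity of translation in $L^1$ and dominated convergence.

Hence $(1+A)^{-1}$ agrees near infinity with an element of $1+\mathcal W$. Near each $E_0\in\operatorname{supp}(1-\chi)$ it agrees with an element of $(1+A(E_0))^{-1}+\mathcal W$. A finite smooth partition of unity completes the proof. ∎

### 5.3 Conclusion

Let $\chi\in C_c^\infty(\mathbb R)$ be real and equal to $1$ near $\mathcal E$. We prove that
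$$\|e^{-itH}(1-\chi(H))\|_{1\to\infty}\lesssim|t|^{-n/2}.\tag{5.4}$$

This implies Theorem 1. Indeed, $H$ is bounded below, so $\chi_a(H)=1-\chi(H)$ for a suitable $\chi$. If zero is regular, we can take $\chi$ supported in $(-\infty,0)$. Then $1-\chi(H)=1_{[0,\infty)}(H)$, and the integrable decay in (5.4) shows that this projection equals $P_{ac}$.

Write $\chi(E)=\int e^{itE}\kappa(t)\,dt$. Fix $M$ as in Lemma 5.2, and put
$$Z(t)=e^{-itH}-\sum_{m=0}^{2M+1}D_m(t).$$
With convolution in $t$, we have
$$e^{-itH}(1-\chi(H))=\sum_{m=0}^{2M+1}(D_m-\kappa*D_m)+(Z-\kappa*Z).$$

Lemma 5.1 bounds each $D_m$. The function $\kappa$ is entire and decays rapidly in horizontal strips, so we may shift the contour:
$$\kappa*D_m(t)=\int\kappa(t-s+i)\,D_m(s-i)\,ds.$$
By Lemma 5.1 this has $L^1\to L^\infty$ norm $O(\langle t\rangle^{-n/2})$.

It remains to treat $Z$. Let $Z_+=1_{t>0}Z$. For $\operatorname{Im}\zeta>0$, the iterated resolvent identity and (5.3) give
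$$i\int e^{it\zeta}Z_+(t)\,dt=G_MWRWG_M=(G_Mw)\,v\,(1+\Gamma v)^{-1}\,\Gamma v\,(wG_M).$$
Pair this identity with $f,g\in L^1\cap L^2$ and let $\operatorname{Im}\zeta\downarrow0$. The left side converges as a tempered distribution. By Lemmas 5.2 and 5.3, the right side converges locally uniformly off $\mathcal E$. So the Fourier transform of $i(Z_+-\kappa*Z_+)$ is
$$(G_Mw)\cdot\big[v\,(1-\chi)(1+\Gamma v)^{-1}\,\Gamma v\big]\cdot(wG_M).$$

The middle factor belongs to $\mathcal W$, by (5.1) and Lemmas 5.3 and 5.4. By Lemma 5.2, the outer factors are transforms of kernels of size $O(\langle t\rangle^{-n/2})$, as maps $L^2\to L^\infty$ and $L^1\to L^2$ respectively. Convolving the three kernels gives
$$\|(Z_+-\kappa*Z_+)(t)\|_{1\to\infty}\lesssim\langle t\rangle^{-n/2}.$$
The part $1_{t<0}Z$ follows by taking adjoints, since $Z(-t)=Z(t)^*$ and $\kappa(-t)=\overline{\kappa(t)}$. This proves (5.4) and Theorem 1. ∎

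## 6. Proof of Theorem 3

Sufficiency is Corollary 2.

For $k<\nu$, Goldberg and Visan [GV] give a real compactly supported $V\in C^k$ for which (1.2) fails as $t\to0$. For bounded $V$ and bounded compactly supported $\varphi$, the operator $e^{-itH}\varphi(H)$ is bounded from $L^1$ to $L^\infty$ uniformly in $t$, because $e^{-H}$ maps $L^1$ to $L^2$. So (1.1) fails for this potential too.

For the remaining assertions, let $b\ge0$ be smooth, with $b(r)=0$ for $r\le1$ and $b(r)=r^{-(n+1)/2}/\log r$ for $r\ge2$. Put
$$V(x)=b(|x|)\,e^{\cos(|x|-x_1)}.$$
The level sets of $|x|-x_1$ are confocal paraboloids, which reflect a spherical wave into a single direction.

This potential lies in $\mathcal C^k_{(n+1)/2}$ for every $k$. By (2.2),
$$V^\sharp(x)\lesssim\frac{\langle x\rangle^{-(n+1)/2}}{\log(2+|x|)},$$
so $V^\sharp\in L^{p,q}$ for every $q>1$. It therefore suffices to show that (1.1) fails for this $V$, for every $a>0$.

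We use the following standard facts [A, AH, Yaf]. Write $L^2_1=\langle x\rangle^{-1}L^2$ and $R_0^+(\lambda^2)=R_0(\lambda^2+i0)$, where $\lambda>0$.

**(S1)** The trace $\hat g(\lambda\,\cdot)\in L^2(S^{n-1})$ depends continuously on $\lambda$ and $g\in L^2_1$. Also,
$$\Big\|\int_{S^{n-1}} e^{-i\lambda x\cdot\omega}h(\omega)\,d\omega\Big\|_{L^2(|x|<\rho)}\le C_\lambda\,\rho^{1/2}\|h\|_2.$$

**(S2)** For $g\in L^2_1$,
$$R_0^+(\lambda^2)g=c_\lambda|x|^{-(n-1)/2}e^{i\lambda|x|}\,\hat g(\lambda x/|x|)+u',$$
where $c_\lambda\ne0$ and $\|u'\|_{L^2(\rho<|x|<2\rho)}=o(\rho^{1/2})$ as $\rho\to\infty$.

**(S3)** The operator $1+VR_0^+(\lambda^2)$ is invertible on $L^2_1$, with inverse continuous in $\lambda$. Since $V\ge0$, there are no bound states, and $f_+=\lim_{t\to\infty}e^{-it\Delta}e^{-itH}f$ exists for all $f\in L^2$. The map $f\mapsto f_+$ intertwines $H$ and $-\Delta$. For $f\in L^2_1$,
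$$\hat f_+(\lambda\omega)=\hat g_\lambda(\lambda\omega),\qquad g_\lambda=(1+VR_0^+(\lambda^2))^{-1}f.$$

Suppose that (1.1) holds. Fix a positive integer $\lambda$ such that $\chi_a=1$ near $\lambda^2$. By (S3) and density, there is a Schwartz function $f$ with
$$c:=\int_{S^{n-1}}\hat g_\lambda(\lambda\omega)\,d\omega\ne0.$$

By the large-time asymptotics of the free flow, $t^{n/2}|e^{-itH}\chi_a(H)f|(2t\xi)$ converges in $L^2_\xi$ to a positive multiple of $|\chi_a(|\xi|^2)\hat f_+(\xi)|$. This limit is therefore bounded. By continuity of the traces, $\hat g_\lambda(\lambda\,\cdot)\in L^\infty(S^{n-1})$.

Let $u=R_0^+(\lambda^2)g_\lambda$. Since $Vu=f-g_\lambda$, the trace $\widehat{Vu}(\lambda\,\cdot)$ is also bounded.

Let $h_L$ be the $L^1$-normalized indicator of the cap of radius $1/L$ about $e_1$. Put $Y_L(x)=\int e^{-i\lambda x\cdot\omega}h_L(\omega)\,d\omega$. Then
$$\int VuY_L\,dx=O(1)\qquad(L\to\infty).$$
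On a dyadic shell $|x|\sim\rho$, (S2) gives $\|Vu\|_2\lesssim\rho^{-n/2}$ and $\|Vu\|_1\lesssim1$. We treat the inner and outer shells separately.

- For $\rho\le L$, we have $|Y_L-e^{-i\lambda x_1}|\lesssim\rho/L$ on the shell.
- For $\rho\ge L$, (S1) and $\|h_L\|_2\lesssim L^{(n-1)/2}$ show that the shell contributes $O((L/\rho)^{(n-1)/2})$.

Summing over the shells gives
$$\int_{|x|<L}V(x)u(x)e^{-i\lambda x_1}dx=O(1).\tag{6.1}$$

On the other hand, by (S2) this integral equals
$$c_\lambda\int_2^L\frac{dr}{r\log r}\int_{S^{n-1}}\hat g_\lambda(\lambda\omega)\,e^{i\lambda r(1-\omega_1)}e^{\cos(r(1-\omega_1))}\,d\omega+o(\log\log L).$$
Write $e^{\cos s}=\sum_{j\in\mathbb Z}\beta_je^{ijs}$. The coefficients $\beta_j$ are positive and summable. By the Riemann–Lebesgue lemma in the variable $\omega_1$, the inner integral tends to $\beta_{-\lambda}c\ne0$ as $r\to\infty$.

So the integral in (6.1) equals $(c_\lambda\beta_{-\lambda}c+o(1))\log\log L$. This contradicts (6.1). ∎

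## 7. Proof of Corollary 4

We use subordination of the wave group to the Schrödinger group, as in [DPR]. Choose $\chi$ in (5.4) so that $\chi(E)\psi(E/\Lambda^2)=0$ for all the $\Lambda$ under consideration.

For $f,g\in L^1\cap L^2$, the function $t^{n/2}\langle e^{-itH}(1-\chi(H))f,g\rangle$ is holomorphic and polynomially bounded in $\operatorname{Im}t<0$. By Phragmén–Lindelöf, (5.4) holds throughout that half-plane.

Put $\sigma=\Lambda t$, and write $e^{i\sigma\sqrt E}e^E\psi(E)=\int m(s)e^{-isE}ds$. Then
$$e^{it\sqrt H}\psi(H/\Lambda^2)=\int m(s)\,e^{-i(s-i)H/\Lambda^2}(1-\chi(H))\,ds.$$
The $L^1\to L^\infty$ norm of this operator is at most $C\Lambda^n\int|m(s)|\langle s\rangle^{-n/2}ds$.

Van der Corput's lemma gives $|m(s)|\lesssim\langle\sigma\rangle^{-1/2}$. Outside the range $|s|\sim|\sigma|$, integration by parts gives $|m(s)|\le C_K(1+|s|+|\sigma|)^{-K}$ for every $K$. Hence the integral is $O(\langle\sigma\rangle^{-(n-1)/2})$. ∎

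## References

[A] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).

[AH] S. Agmon, L. Hörmander, *Asymptotic properties of solutions of differential equations with simple characteristics*, J. Analyse Math. 30 (1976).

[BG] M. Beceanu, M. Goldberg, *Schrödinger dispersive estimates for a scaling-critical class of potentials*, Comm. Math. Phys. 314 (2012).

[CCV1] F. Cardoso, C. Cuevas, G. Vodev, *Dispersive estimates for the Schrödinger equation in dimensions four and five*, Asymptot. Anal. 62 (2009); arXiv:0802.1987.

[CCV2] F. Cardoso, C. Cuevas, G. Vodev, *Dispersive estimates for the Schrödinger equation with potentials of critical regularity*, Cubo 11 (2009).

[CCV3] F. Cardoso, C. Cuevas, G. Vodev, *High frequency dispersive estimates for the Schrödinger equation in high dimensions*, arXiv:0911.1611.

[CV] F. Cardoso, G. Vodev, *Optimal dispersive estimates for the wave equation with $C^{(n-3)/2}$ potentials in dimensions $4\le n\le7$*, Comm. Partial Differential Equations 37 (2012); arXiv:1011.3919.

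[DPR] P. D'Ancona, V. Pierfelice, F. Ricci, *On the wave equation associated to the Hermite and the twisted Laplacian*, J. Fourier Anal. Appl. 16 (2010).

[EG] M. B. Erdoğan, W. R. Green, *Dispersive estimates for the Schrödinger equation for $C^{(n-3)/2}$ potentials in odd dimensions*, Int. Math. Res. Not. 2010, no. 13, 2532–2565.

[FY] D. Finco, K. Yajima, *The $L^p$ boundedness of wave operators for Schrödinger operators with threshold singularities II. Even dimensional case*, J. Math. Sci. Univ. Tokyo 13 (2006).

[Gu] S. Gutiérrez, *Non trivial $L^q$ solutions to the Ginzburg–Landau equation*, Math. Ann. 328 (2004).

[GV] M. Goldberg, M. Visan, *A counterexample to dispersive estimates for Schrödinger operators in higher dimensions*, Comm. Math. Phys. 266 (2006), 211–238.

[JSS] J.-L. Journé, A. Soffer, C. D. Sogge, *Decay estimates for Schrödinger operators*, Comm. Pure Appl. Math. 44 (1991).

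[KRS] C. E. Kenig, A. Ruiz, C. D. Sogge, *Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators*, Duke Math. J. 55 (1987).

[Mi] H. Mizutani, *Uniform Sobolev estimates for Schrödinger operators with scaling-critical potentials and applications*, Anal. PDE 13 (2020); arXiv:1609.03253.

[MV] S. Moulin, G. Vodev, *Low-frequency dispersive estimates for the Schrödinger group in higher dimensions*, Asymptot. Anal. 55 (2007); arXiv:0704.1200.

[RS] I. Rodnianski, W. Schlag, *Time decay for solutions of Schrödinger equations with rough and time-dependent potentials*, Invent. Math. 155 (2004).

[Y] K. Yajima, *The $W^{k,p}$-continuity of wave operators for Schrödinger operators*, J. Math. Soc. Japan 47 (1995).

[Yaf] D. R. Yafaev, *Mathematical Scattering Theory: Analytic Theory*, Amer. Math. Soc., 2010.
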